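\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{maintheorem}{Theorem 7.1}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\begin{center}
{\bf Variations of Hodge Structure, Rigid Local Systems,\\
and Real Monodromy Groups}
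\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip .5cm

\centerline{\bf Abstract}
\noindent By a result of C. Simpson, the real monodromy group of a polarized
variation of Hodge structure is of Hodge type. We prove the converse in geometric
form: every connected semisimple real group of Hodge type without compact factors
is the monodromy group of a local system of geometric origin. For this purpose we
construct rigid local systems on $\PP^1-\{0,1,\infty\}$ with Zariski dense
monodromy in each noncompact simple group of Hodge type. They include analogs of
the hypergeometric local systems for all five exceptional groups.

\section{Introduction}

Let $S$ be a smooth complex algebraic variety and
$$
   \rho:\pi_1(S,s_0)\to GL(V_{\R})
$$
be a representation. For projective $S$, the representations which underlie
polarized variations of Hodge structure are characterized in \cite{Simpson} by
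means of a $\C^*$ action on Higgs bundles. This criterion is the starting point of
\cite{Pearlstein}, where such Higgs bundles are attached to mixed variations. It
also restricts the Zariski closure $G\subseteq GL(V_{\R})$ of the image of
$\rho$: the group $G$ must be of \emph{Hodge type} \cite[\S 4]{Simpson}. Up to
isogeny, the noncompact simple groups of Hodge type are
\begin{equation}\label{list}
\begin{gathered}
 SU(p,q),\quad SO(2p,q),\quad SO^*(2n),\quad Sp(2n,\R),\quad Sp(p,q),\\
 G_{2(2)},\quad F_{4(4)},\quad F_{4(-20)},\quad E_{6(2)},\quad E_{6(-14)},\\
 E_{7(7)},\quad E_{7(-5)},\quad E_{7(-25)},\quad E_{8(8)},\quad E_{8(-24)}.
\end{gathered}
\end{equation}
The same list describes the noncompact real factors of the Mumford--Tate groups of
abstract polarized Hodge structures \cite{GGK}.

We ask which of these groups occur in the cohomology of families of algebraic
varieties. The difficulty is that, because of Griffiths transversality, a general
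point of a non-classical period domain does not come from geometry. Our main
result is that all of them occur.

\begin{maintheorem}
Let $G$ be a connected semisimple real algebraic group without compact factors.
The following are equivalent:
\begin{description}
\item[(1)] $G$ is of Hodge type.
\item[(2)] $G$ is the Zariski closure of the monodromy of a real local system of
geometric origin on a smooth quasi-projective variety.
\end{description}
If $G$ is almost simple and of Hodge type, then the base can be taken to be
$\PP^1-\{0,1,\infty\}$, and there are infinitely many such $G$-local systems which
are cohomologically rigid.
\end{maintheorem}

It follows that \eqref{list} is exactly the list of noncompact simple real factors
of the Mumford--Tate groups of smooth projective varieties
[Corollary \ref{MT}].

\begin{remark}
The corresponding question for complex groups goes back to Serre \cite{Serre}.
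Motives of exceptional type were constructed by Dettweiler and Reiter \cite{DR}
for $G_2$, by Yun \cite{Yun} for $G_2$, $E_7$ and $E_8$, and in \cite{BCE} for
$E_6$. A rigid triple for $F_4$ is given in \cite{GLY}. The triples of
\cite{DR,Yun,GLY} contain a regular unipotent element, so they can only lead to
quasi-split real forms. Among the classical groups, the Hermitian ones come from
families of abelian varieties, and many others from the hypergeometric groups of
Beukers and Heckman \cite{BH}. We know of no earlier geometric realization of, for
instance, $F_{4(-20)}$ or $E_{8(-24)}$.
\end{remark}

The proof has two ingredients. One is the theorem of F\ae rgeman \cite{Faergeman}
that rigid $G$-local systems on curves are of geometric origin, which extends the
theorem of Katz \cite{KatzR} for $GL_n$. The other, which occupies most of this
paper, is a construction of rigid local systems in a prescribed real form. We show
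that, under a numerical condition, a rigid local system for a maximal Levi subgroup
$M$ of $G$ deforms to a Zariski dense rigid local system for $G$. It does so in
\emph{both} of the real forms of $G$ which extend the given real form of $M$.

The construction is particularly simple in type $E$. We start from a hypergeometric
group of rank five in which one generator has the fifth roots of unity as
eigenvalues, and climb the chain
$$
   A_4\subset D_5\subset E_6\subset E_7\subset E_8 .
$$
At the top we obtain a seven parameter family of rigid $E_8$-local systems. Their
local monodromies are an element of order five, a root element, and a semisimple
element in the kernel of a single root.

\begin{remark}
Deforming a representation along a chain of subgroups, in order to make it Zariski
dense, is a device used by Larsen, Lubotzky and Marion \cite{LLM} for non-rigid
triples. A link between rigid local systems and the walls of the multiplicative
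eigenvalue problem appears in the work of Belkale \cite{Belkale}. The number five
is consistent with the fact that five root elements are needed to generate $E_8$
\cite{CSUW}.
\end{remark}

\begin{remark}
We do not prescribe the Hodge cocharacter or the $\Q$-form of the group. In
particular, we do not settle the motivic nature of the exceptional Shimura
varieties. Our method also gives the compact forms of the classical groups and of
$F_4$, but we do not treat the other four compact exceptional groups.
\end{remark}

The plan of the paper is as follows. Real forms and rigid triples are discussed in
\S 2, and hypergeometric groups in \S 3. The deformation theorem is proved in \S 4.
We apply it to the classical groups in \S 5 and to the exceptional groups in \S 6.
Theorem 7.1 is deduced in \S 7.

We end this section with the definitions used above and the statement of
F\ae rgeman's theorem.

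\begin{definition}
A connected semisimple real algebraic group is of Hodge type if it has a compact
maximal torus, or equivalently, if its Cartan involution is inner.
\end{definition}

\begin{definition}
A complex local system $\V$ on $S$ is of geometric origin if there are a dense
Zariski open set $U\subseteq S$ and a smooth projective morphism $f:Y\to U$ such
that $\V|_U$ is a direct summand of $\bigoplus_i R^if_*\C$. A real local system is
of geometric origin if its complexification is.
\end{definition}

\begin{theorem}[\cite{Faergeman}]\label{faerg}
Let $S$ be a smooth complex curve, $G_{\C}$ a connected semisimple group, and
$\rho:\pi_1(S)\to G_{\C}$ a representation whose image lies in no proper parabolic
subgroup. Suppose that $\rho$ has quasi-unipotent local monodromies and is rigid,
i.e.\ that its class is isolated among representations with the same local
conjugacy classes. Then the local system attached to $\rho$ by any algebraic
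representation of $G_{\C}$ is of geometric origin.
\end{theorem}

\section{Preliminary Remarks}

Let $G_{\C}$ be a connected reductive complex group, $T$ the maximal compact
subgroup of a maximal torus, and $\Phi$ the set of roots. Let $\tau$ denote
conjugation with respect to a compact form containing $T$. A \emph{sign} is a
homomorphism
$$
   \eps:\Z\Phi\to\{\pm1\}.
$$
It defines an involution $\iota_\eps$ of $G_{\C}$ which fixes $T$ and acts by
$\eps(\gamma)$ on the root space of $\gamma$. In \S\S 2--6, a \emph{real form} $G$
means the identity component of the fixed group of $\tau\iota_\eps$ for some
$\eps$. We write $G'$ for its derived group, and $\fg$ for the Lie algebra of $G'$.

The following facts are standard. Every simple real Lie algebra of Hodge type
arises in this way, with $\fg_{\C}$ simple. Signs which are conjugate under the
Weyl group give isomorphic real forms, and $G$ is compact exactly when $\eps=1$.
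The real forms of $GL_n$ are the groups $U(p,q)$. A set of simple roots determines
a Levi subgroup of $G_{\C}$, and the restriction of $\eps$ determines a real form
$M$ of it with $T\subseteq M\subseteq G$. An element of $G$ is called
\emph{elliptic} if it is conjugate into $T$.

\begin{definition}
A triple in $G$ consists of elements $g_1,g_2,g_3\in G$ with $g_1g_2g_3=1$. Let
$\Gamma$ be the group they generate. The defect of a representation $U$ of $\Gamma$
is
$$
   \delta(U)=\dim U-\sum_{i=1}^3\dim U^{g_i}.
$$
The triple is \emph{dense} if the Zariski closure of $\Gamma$ contains $G'$, and
\emph{rigid} if it is dense and $\delta(\fg)=0$. It is \emph{admissible} if each
$g_i$ is elliptic or unipotent.
\end{definition}

The defect is additive on direct sums, and is unchanged by complexification and by
duality. A triple is dense exactly when $\Ad\Gamma$ is Zariski dense in the adjoint
group, and this is an open condition \cite[Proposition 8.2]{AB}. A cyclic
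permutation of a triple is again a triple.

\begin{lemma}\label{diff}
Let $H\subseteq G$ be a connected Lie subgroup containing $T$, and suppose that the
Killing form of $\fg$ is non-degenerate on $\fh=\fg\cap\Lie H$. Let $(g_i)$ be a
triple in $H$. Then the differential at the identity of
$$
   H^3\to H,\qquad (h_1,h_2,h_3)\mapsto \prod_{i=1}^3 h_ig_ih_i^{-1}
$$
has as its image the orthogonal complement of $\fh^{\Gamma}$ in $\fh$.
\end{lemma}

\begin{proof}
Writing $g_i$ for $\Ad g_i$, the image is
$$
  (1-g_1)\fh+g_1(1-g_2)\fh+g_1g_2(1-g_3)\fh .
$$
A vector of $\fh$ is orthogonal to the first term if and only if it is fixed by
$g_1$. Such a vector is orthogonal to the second term if and only if it is fixed by
$g_2$, and it is then orthogonal to the third.
\end{proof}

By the implicit function theorem and the openness of density, we obtain:

\begin{corollary}\label{move}
Let $(g_i)$ be a dense triple, and let $g_i'\in g_iG'$ be sufficiently close to
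$g_i$. Then there is a dense triple whose members are conjugate to
$g_1',g_2',g_3'$.
\end{corollary}

\section{Hypergeometric Groups}

All of our constructions start from the following triples. Let $n\geq2$, and let
$a_1,\dots,a_n,b_1,\dots,b_n$ be $2n$ distinct points of the unit circle. List
these points in cyclic order. Let $p$ and $q$ be the numbers of $b$'s in odd and in
even positions respectively.

\begin{theorem}[{\cite[\S\S 3--4]{BH}}]\label{BH}
There is an irreducible triple $(h_1,h_2,h_3)$ in $U(p,q)$ such that $h_1$ has
eigenvalues $a_j$, $h_3$ has eigenvalues $b_j^{-1}$, and $h_2-1$ has rank one. If
$\{a_j\}$ and $\{b_j\}$ are stable under complex conjugation, the triple preserves
a real structure on $\C^n$.
\end{theorem}

Put $c=\det h_2=\prod b_j/\prod a_j$. The elements $h_1$ and $h_3$ are elliptic,
because their eigenvalues are distinct and of modulus one. The element $h_2$ is
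elliptic if $c\neq1$, and is a transvection if $c=1$. In either case
\begin{equation}\label{slrigid}
  \delta(\mathfrak{sl}_n)=(n^2-1)-(n-1)-(n-1)^2-(n-1)=0 .
\end{equation}

\begin{lemma}\label{big}
Suppose that no ratio $b_j/b_k$ with $j\neq k$ is a root of unity. Let $H$ be the
Zariski closure in $GL_n(\C)$ of the group generated by the triple.
\begin{description}
\item[(a)] If $c\neq\pm1$, or if $c=1$ and $n$ is $2$ or odd, then
$H\supseteq SL_n$.
\item[(b)] If $c=-1$ and $n\geq 3$, then $H$ contains a conjugate of $SO_n$.
\end{description}
\end{lemma}

\begin{proof}
The group $H$ is irreducible, hence reductive. Some power of $h_3$ lies in $H^0$,
and it has distinct eigenvalues. Thus $\C^n$ is a multiplicity free $H^0$-module,
and $h_3$ preserves each of its irreducible summands. By irreducibility, $h_2$
permutes the summands transitively. Since $h_2-1$ has rank one, there can be more
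than one summand only if $n=2$ and $c=-1$. So $H^0$ is irreducible.

By \cite[Theorem 1.4]{KatzE}, an irreducible semisimple subalgebra of
$\mathfrak{sl}_n$ which is normalized by a pseudo-reflection of determinant $c$ is
either $\mathfrak{sl}_n$, or $\mathfrak{sp}_n$ with $c=1$, or $\mathfrak{so}_n$
with $c=-1$. Apply this to the derived algebra of $\Lie H$.
\end{proof}

\section{Deformation from a Levi Subgroup}

Let $G$ be a real form with $\fg_{\C}$ simple. The coefficient of a chosen simple
root defines a grading
$$
   \fg_{\C}=\bigoplus_k\,\fg_k .
$$
Let $M\subset G$ be the Levi subgroup given by the remaining simple roots. Let
$\fs$ be the Lie algebra of $M'$, and assume that $\fs_{\C}$ is simple. Then
$$
   \fm:=\fg\cap\fg_0=\fs\oplus\R z,
$$
where $z$ is orthogonal to $\fs$ and $\operatorname{ad}z$ acts on $\fg_k$ as
$k\sqrt{-1}$. Each nonzero $\fg_k$ with $k\neq0$ is an irreducible $\fg_0$-module
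\cite{ABS}, and $\fg_{-1}\oplus\fg_0\oplus\fg_1$ generates $\fg_{\C}$.

\begin{theorem}\label{step}
Let $(m_1,m_2,m_3)$ be a rigid triple in $M$ with $m_3\in T$, and let
$A\subseteq T\cap G'$ be a torus. Assume:
\begin{description}
\item[(1)] For $k\neq0$, the triple fixes no nonzero vector of $\fg_k$.
\item[(2)] $\delta(\fg_1)=1$, and $\delta(\fg_k)=0$ for $k\geq2$.
\item[(3)] Every root of $G$ which is trivial on $m_3$ is trivial on $A$.
\item[(4)] $\Lie A$ is contained neither in $\fs$ nor in $\R z$.
\end{description}
Then for every $a$ in some non-empty open subset of $A$, there is a rigid triple in
$G$ whose members are conjugate to $m_1$, $m_2$ and $m_3a$.
\end{theorem}

The hypotheses do not involve the value of $\eps$ on the chosen simple root. This
is the reason why the theorem will produce all real forms.

The idea of the proof is a dimension count. The triples of the given type form a
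manifold, inside which those conjugate into a proper subgroup containing $M$ have
codimension at least two.

\begin{proof}
Let $\Gamma$ be the group generated by the $m_i$. By density in $M$ and (1), we
have $\fg^{\Gamma}=\R z$.

\emph{Step 1: Intermediate subalgebras.} Let $\fh$ be a real subalgebra with
$\fm\subseteq\fh\subseteq\fg$. Then $\fh_{\C}$ is a sum of some of the $\fg_k$,
and the set of indices is symmetric because $\bar\fg_k=\fg_{-k}$. So there are
finitely many such $\fh$, and the Killing form is non-degenerate on each. If
$\fh\neq\fg$ then $\fg_{\pm1}$ do not occur. Since $\delta(\fs)=0$ and
$\delta(\R z)=-2$, hypothesis (2) gives
\begin{equation}\label{defects}
   \delta(\fg)=0,\qquad \delta(\fh)=-2\quad\text{for }\fh\neq\fg .
\end{equation}
Moreover,
\begin{equation}\label{H1}
   H^1(\fh,\fg/\fh)=0 .
\end{equation}
Indeed, if $\fh\neq\fm$ then $\fh$ is semisimple. If $\fh=\fm$, then its central
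element $z$ acts invertibly on $\fg/\fm$. Let $H\supseteq M$ be the connected
subgroup with Lie algebra $\fh+\Lie T$. It is the identity component of the
normalizer of $\fh$.

\emph{Step 2: The manifolds of triples.} Let $Z_i$ be the identity component of
the centralizer of $m_i$ in $G$. By (3), $Z_3$ centralizes $A$. Hence a point
$x=(h_1,h_2,h_3,a)$ of
$$
   X_H=\prod_{i=1}^3 H/(H\cap Z_i)\times A\ \subseteq\ X_G
$$
determines elements
$$
  g_1(x)=h_1m_1h_1^{-1},\qquad g_2(x)=h_2m_2h_2^{-1},\qquad
  g_3(x)=h_3m_3ah_3^{-1}.
$$
We work in a small neighborhood of $x_0=(1,1,1,1)$. There, $m_3a$ and $m_3$ have
the same centralizer in $\fg$.

Let $\mathcal Z_H\subset X_H$ be the locus where $g_1g_2g_3=1$. The product map
takes values in $H\cap G'$. By Lemma \ref{diff}, the image of its differential at
$x_0$ contains $z^{\perp}\cap\fh$. It also contains $\Lie A$, which is not
orthogonal to $z$ by (4). So the product map is a submersion at $x_0$, and
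$\mathcal Z_H$ is a manifold of dimension
\begin{equation}\label{dim}
  \sum_i(\dim\fh-\dim\fh^{m_i})+\dim A-\dim\fh=\dim\fh+\delta(\fh)+\dim A .
\end{equation}

For each $\fh\neq\fg$, consider the points $\exp(Y)\cdot x$. Here $Y$ runs over a
small closed ball in $\fh^{\perp}$, the point $x$ runs over a small compact
neighborhood of $x_0$ in $\mathcal Z_H$, and $G$ acts diagonally on the first three
factors. Let $\mathcal N\subseteq\mathcal Z_G$ be the union of these finitely many
compact sets. By \eqref{defects} and \eqref{dim}, each is contained in the smooth
image of a manifold of dimension $\dim\mathcal Z_G-2$. Thus the complement of
$\mathcal N$ is open and dense in $\mathcal Z_G$. We shall use the following
property of $\mathcal N$.
\begin{description}
\item[$(*)$] Suppose that $x_n\to x_0$ in $\mathcal Z_G$ and $\gamma_n\to1$ in $G$.
If $\fh\neq\fg$ and $\gamma_n^{-1}g_i(x_n)\gamma_n\in H$ for all $i$ and $n$, then
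$x_n\in\mathcal N$ for large $n$.
\end{description}
To prove it, consider the map $X_G\to(G/H)^3$ given by the cosets $g_i(x)H$. It is
constant on $X_H$. Since $\fg=\fh\oplus\fh^{\perp}$ as a $\Gamma$-module, its
differential at $x_0$ is injective on the normal space
$\bigoplus_i\fh^{\perp}/(\fh^{\perp})^{m_i}$ of $X_H$. Therefore a point near $x_0$
with all $g_i(x)\in H$ belongs to $X_H$. Now write $\gamma_n\in\exp(Y_n)H$ with
$Y_n\to0$ in $\fh^{\perp}$. Then $\exp(-Y_n)\cdot x_n\in\mathcal Z_H$ for large
$n$, which gives $(*)$.

\emph{Step 3: Centralizers.} We claim that if $x\in\mathcal Z_G-\mathcal N$ is
close to $x_0$, then its triple fixes no nonzero vector of $\fg$.

If not, there are points $x_n\to x_0$ outside $\mathcal N$ with nonzero fixed
vectors $z_n$. Since $\fg^{\Gamma}=\R z$, we may rescale and assume $z_n\to z$. The
map
$$
   \fm^{\perp}\times\fm\to\fg,\qquad (Y,w)\mapsto\Ad(\exp Y)w
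$$
is a local diffeomorphism at $(0,z)$. So after conjugating by elements which tend
to $1$, we may assume $z_n\in\fm$. Write a member of the conjugated triple as
$\exp(Y)m$, with $Y\in\fm^{\perp}$ small and $m\in M$ close to $m_i$. The pairs
$(Y,\Ad(m)z_n)$ and $(0,z_n)$ are close to $(0,z)$ and have the same image, so
$Y=0$. The conjugated triple thus lies in $M$, contrary to $(*)$.

By the claim and Lemma \ref{diff}, the projection $\mathcal Z_G\to A$ is a
submersion at all points of $\mathcal Z_G-\mathcal N$ close to $x_0$.

\emph{Step 4: Density.} For almost all $a\in A$, the closure of the group generated
by $m_3a$ contains $A$. By Step 3, we can choose $x_n\to x_0$ in
$\mathcal Z_G-\mathcal N$ whose $A$-components have this property. Let
$\fh_n\subseteq\fg$ be the Lie algebra of the Zariski closure, in the real adjoint
group, of the group generated by the $g_i(x_n)$. Pass to a subsequence along which
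$\fh_n$ has constant dimension and converges to a subalgebra $\fh$.

The limit $\fh$ contains $\Lie A$ and is stable under $\Gamma$, hence under $M'$.
By (4), $[\fs,\Lie A]$ is a nonzero subspace of $\fs\cap\fh$. As $\fs$ is simple,
$\fs\subseteq\fh$. Using (4) again, $z\in\fh$. So $\fh$ is one of the subalgebras
of Step 1.

By \eqref{H1} and Richardson's rigidity theorem for subalgebras \cite{Richardson},
we have $\fh_n=\Ad(\gamma_n)\fh$ for large $n$, with $\gamma_n\to1$. The elements
$\gamma_n^{-1}g_i(x_n)\gamma_n$ normalize $\fh$ and tend to $m_i\in H$, so they lie
in $H$ for large $n$. By $(*)$, this forces $\fh=\fg$.

Thus the triple of $x_n$ is dense for large $n$, and it is rigid by
\eqref{defects}. Corollary \ref{move} lets us vary its $A$-component in an open set.
\end{proof}

If the initial triple is admissible, then so are the resulting ones.

\section{Classical Groups}

\begin{theorem}\label{classical}
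For $n\geq 2$, every real form of $GL_n$, $Sp_{2n}$ or $SO_{2n+1}$ contains an
admissible rigid triple. The same holds for $SO_{2n}$ when $n\geq4$.
\end{theorem}

\begin{proof}
For $U(p,q)$, apply Theorem \ref{BH}, equation \eqref{slrigid} and Lemma \ref{big}
to generic points in a suitable cyclic order.

In the other cases, take for $M$ the Levi subgroup of type $GL_n$. Thus $M=U(p,q)$
for some $p+q=n$. If $V$ denotes its standard representation, the nonzero $\fg_k$
with $k>0$ are
$$
\begin{array}{lll}
 Sp_{2n}:   & \fg_1=\Sym^2V,      & \\
 SO_{2n+1}: & \fg_1=V,            & \fg_2=\Lambda^2V,\\
 SO_{2n}:   & \fg_1=\Lambda^2V.   &
\end{array}
$$

Label each of the indices $1,\dots,2n$ by $a$ or $b$, so that
\begin{description}
\item{$\bullet$} $k$ and $2n-k$ have the same label for $1\leq k\leq n-2$;
\item{$\bullet$} exactly $p$ odd indices and $q$ even indices have the label $b$.
\end{description}
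This is possible because $k$ and $2n-k$ have the same parity, while the four
unconstrained indices $n-1,n,n+1,2n$ include both parities. Choose angles
$$
   -\pi<\theta_1<\dots<\theta_{2n}<\pi,\qquad
   \theta_{2n-k}=-\theta_k\quad(1\leq k\leq n-2).
$$
Two of the indices $n-1,n,n+1$ have the same label. For $Sp_{2n}$ and $SO_{2n+1}$,
we require the angles of two such indices to be opposite as well. Apart from these
relations, take the angles and $\pi$ to be linearly independent over $\Q$. The
number $P$ of opposite pairs is $n-2$ for $SO_{2n}$, and $n-1$ otherwise.

Let $(h_i)$ be the triple in $U(p,q)$ attached to the labelled points
$e^{i\theta_k}$. The determinant $c$ has infinite order. By Lemma \ref{big} the
triple is Zariski dense in $GL_n$. It is therefore rigid, and satisfies hypothesis
(1) of Theorem \ref{step}. The element $h_2$ has eigenvalues $1,\dots,1,c$. Each
opposite pair gives one fixed vector of $h_1$ or $h_3$ in $\Sym^2V$, and one in
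$\Lambda^2V$, and these span the fixed spaces. Hence
$$
   \delta(V)=1,\qquad \delta(\Sym^2V)=n-P,\qquad \delta(\Lambda^2V)=n-1-P .
$$
This is hypothesis (2) in all three cases.

The angle $\theta_{2n}$ belongs to no opposite pair. After a cyclic permutation and
a conjugation, we may assume that the corresponding eigenvalue is a diagonal entry
of the third member $m_3\in T$. Let $A$ be the circle which rotates that entry. The
roots trivial on $m_3$ are the $\pm(e_j+e_k)$ coming from opposite pairs, so (3)
holds. Since $n\geq2$, so does (4).
\end{proof}

\section{Exceptional Groups}

We begin with type $E$. Number the simple roots $\alpha_1,\dots,\alpha_8$ of $E_8$
as in Bourbaki, so that $\alpha_1,\alpha_3,\alpha_4,\dots,\alpha_8$ form a chain
and $\alpha_2$ is joined to $\alpha_4$. For $4\leq j\leq8$, let $\Phi_j$ be the
root system generated by $\alpha_1,\dots,\alpha_j$. Given a sign $\eps$, let $M_j$
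be the corresponding Levi subgroup. Put $T_j=T\cap M_j'$, and let $\fs_j$ and
$\ft_j$ be the Lie algebras of $M_j'$ and $T_j$.

Let $\zeta=e^{2\pi i/5}$, and define $\kappa\in T$ by
$$
   \gamma(\kappa)=\zeta^{\operatorname{ht}\gamma},\qquad\gamma\in\Phi_8,
$$
where $\operatorname{ht}$ denotes the height. The number of positive roots of
height $k$ equals the number of exponents which are at least $k$ \cite{Kostant}.
This determines the number $N_j$ of positive roots of $\Phi_j$ which are trivial on
$\kappa$:
$$
\begin{array}{c|c|l|c|c}
 j&\Phi_j&\text{exponents}&\text{Coxeter number }h_j&N_j\\ \hline
 4&A_4&1,2,3,4&5&0\\
 5&D_5&1,3,4,5,7&8&2\\
 6&E_6&1,4,5,7,8,11&12&5\\
 7&E_7&1,5,7,9,11,13,17&18&10\\
 8&E_8&1,7,11,13,17,19,23,29&30&20
\end{array}
$$

Say that a triple in $M_j$ has \emph{type $t$}, for $t\in T$, if $g_3$ is conjugate
to $t$ in $M_j$, while $g_1$ and $g_2$ are conjugate in the complexification of
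$M_j$ to $\kappa$ and to a root element respectively. The class of root elements
has dimension $2h_j-2$. So if exactly $n$ positive roots of $\Phi_j$ are trivial
on $t$, such a triple has
\begin{equation}\label{Edefect}
 \delta(\fs_j)=(2h_j-2)-(j+2N_j)-(j+2n)=
 \begin{cases}-2n,& j\leq7,\\ 2-2n,& j=8.\end{cases}
\end{equation}
Thus $t$ should be regular up to $E_7$, and should lie in the kernel of one
positive root of $E_8$. We impose the last condition from the start, by setting
$$
   \beta=\alpha_5+\alpha_6+\alpha_7+\alpha_8,\qquad
   \mathcal T_j=\{\,t\in\kappa^{-1}T_j\mid \beta(t)=1\,\}.
$$
The components of $\mathcal T_j$ are cosets of the torus
$A_j=(T_j\cap\ker\beta)^0$.

\begin{lemma}\label{generic}
Let $4\leq j\leq7$. Then $\beta$ is nonzero on $\ft_j$, and no root
$\gamma\neq\pm\beta$ of $\Phi_{j+1}$ is trivial on a component of $\mathcal T_j$.
\end{lemma}

\begin{proof}
Grade $\Phi_{j+1}$ by the coefficient of $\alpha_{j+1}$. The roots of degree one
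restrict on $\ft_j$ to the weights of a minuscule representation, of dimension
$10$, $16$, $27$ or $56$. None of these weights is proportional to a root of
$\Phi_j$. Two of them are proportional only if they are opposite, and this occurs
only for $j=7$. The only root of degree greater than one is the highest root
$\theta$ of $E_8$, for $j=7$. It is orthogonal to $\Phi_7$ and has height $29$.

The root $\gamma_j=\alpha_5+\dots+\alpha_{j+1}$ has degree one, and
$\beta-\gamma_j$ is orthogonal to $\Phi_j$. So $\beta=\gamma_j\neq0$ on $\ft_j$. A
root which is constant on a coset of $A_j$ restricts on $\ft_j$ to a multiple of
$\beta$. Up to sign, it is therefore $\gamma_j$ if $j\leq6$, and one of $\beta$,
$\theta-\beta$, $\theta$ if $j=7$. For $t\in\mathcal T_j$ we have
\begin{align*}
  \gamma_j(t)&=(\beta-\gamma_j)(\kappa)=\zeta^{7-j}\neq1 &&(j\leq6),\\
  (\theta-\beta)(t)&=\theta(t)=\zeta^{-29}\neq1 &&(j=7).\qedhere
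\end{align*}
\end{proof}

\begin{lemma}\label{base}
Suppose that $\eps$ is non-trivial on $\Phi_4$. After replacing $\eps$ by a
conjugate under the Weyl group of $\Phi_4$, the group $M_4$ contains an admissible
rigid triple of type $t$ for every $t$ in a non-empty open subset of
$\mathcal T_4$.
\end{lemma}

\begin{proof}
The group $M_4'$ is $SU(4,1)$ or $SU(3,2)$. Write $\kappa=\kappa'd$, where
$\kappa'\in T_4$ has diagonal entries $\zeta^2,\zeta,1,\zeta^{-1},\zeta^{-2}$, and
$d$ is central in $M_4$ with $d^5=1$. On $T_4$, the character $\beta$ is the
product of two diagonal entries, or its inverse. So for $t'\in T_4$, the condition
$t'd^{-1}\in\mathcal T_4$ says that the product of two specified entries of $t'$ is
a specified fifth root of unity.

In Theorem \ref{BH}, take for the $a_k$ the five fifth roots of unity. Take
$b_k=e^{2\pi iu_k/5}$, with
$$
   u=(0.3,\ 0.7,\ 0.5,\ 3.6,\ 4.9)\qquad\text{or}\qquad
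   u=(0.3,\ 0.7,\ 1.5,\ 3.4,\ 4.1).
$$
Counting from the point $1$, the $b$'s occupy the positions $2,3,4,8,10$ in the
first case and $2,3,5,8,10$ in the second. This gives the two required signatures.
In both cases $\prod b_k=1$ and $b_1b_2=\zeta$. Multiplying all $b_k$ by a power
of $\zeta$ preserves the signature and the product $\prod b_k$, and lets us give
$b_1b_2$ any value in $\mu_5$. Next perturb the $b_k$, keeping $\prod b_k$ and
$b_1b_2$ fixed, so that no ratio $b_k/b_l$ with $k\neq l$ is a root of unity.

The resulting triple $(h_i)$ lies in $SU(p,q)$, and $h_2$ is a transvection. It is
rigid by Lemma \ref{big}(a) and \eqref{slrigid}. Order the eigenlines of $h_3$ so
that those of $b_1^{-1}$ and $b_2^{-1}$ occupy the two specified positions. The
signs of the Hermitian form on the eigenlines then define a sign on $\Phi_4$. It is
conjugate under $S_5$ to the restriction of $\eps$, so we may assume that the two
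agree. Now $(h_1d,\,h_2,\,h_3d^{-1})$ is an admissible rigid triple in $M_4$ of
type $h_3d^{-1}\in\mathcal T_4$. Corollary \ref{move} gives an open set of types.
\end{proof}

\begin{theorem}\label{E}
Let $\eps$ be as in the conclusion of Lemma \ref{base}, and let $4\leq j\leq8$.
Then $M_j$ contains an admissible rigid triple of type $t$ for every $t$ in a
non-empty open subset of $\mathcal T_j$. Consequently, every noncompact real form
of an adjoint group of type $E_6$, $E_7$ or $E_8$ contains an admissible rigid
triple.
\end{theorem}

\begin{proof}
Assume the first statement for some $j\leq7$. By Lemma \ref{generic}, we can choose
$t$ in the given open set so that no root of $\Phi_{j+1}$ other than $\pm\beta$ is
trivial on $t$. Note that $\beta\in\Phi_{j+1}$ only when $j=7$. We apply Theorem
\ref{step} to a triple with $m_3=t$, taking
$$
   M=M_j,\qquad G=M_{j+1},\qquad A=A_{j+1}.
$$

The space $\fg_1$ is a non-trivial irreducible $\fs_j$-module. For $k\geq2$, the
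space $\fg_k$ is zero unless $(j,k)=(7,2)$. In that case it is the line given by
the character $\theta$ of $M_7$, which is trivial on $m_2$ and non-trivial on $m_1$
and $m_3$. This proves (1), and shows that $\delta(\fg_k)=0$ for $k\geq2$. By
\eqref{Edefect}, $\delta(\fs_j)=\delta(\fs_{j+1})=0$. Since
$$
   \delta(\fs_{j+1})=\delta(\fs_j)-2+2\,\delta(\fg_1),
$$
we get $\delta(\fg_1)=1$, which completes (2). Hypothesis (3) holds by the choice
of $t$. Finally, $\Lie A$ is a hyperplane in $\ft_{j+1}$, of dimension at least
four, and it differs from $\ft_j$ by Lemma \ref{generic}. This gives (4). As
$tA_{j+1}$ is a component of $\mathcal T_{j+1}$, the induction is complete.

A noncompact real form of type $E_j$ is given by a sign on $\Phi_j$ which takes the
value $-1$ on some root. All roots are conjugate, so we may assume that this root
lies in $\Phi_4$. Extend the sign to $\Phi_8$ in any way, apply the first
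statement, and project to the adjoint group of $M_j$.
\end{proof}

Each of the two remaining types requires a single application of Theorem
\ref{step}.

\begin{theorem}\label{F4}
The groups $F_{4(-20)}$ and $F_{4(4)}$, and the compact form of $F_4$, contain
admissible rigid triples.
\end{theorem}

\begin{proof}
The roots are $\pm e_k\pm e_l$, $\pm e_k$ and $\frac12(\pm1,\pm1,\pm1,\pm1)$. For
$x\in\R^4$, let $[x]\in T$ be the element on which a root $\gamma$ takes the value
$e^{2\pi i(\gamma,x)}$. Grade the roots by twice their last coordinate. Then $M$
has type $B_3$, and the nonzero $\fg_k$ with $k>0$ are
$$
 \fg_1:\ \tfrac12(\pm1,\pm1,\pm1,1),\qquad\qquad
 \fg_2:\ e_4,\ \ e_4\pm e_k\quad(k\leq3).
$$
These are the spin and vector representations of $\fs$, so hypothesis (1) will be
automatic. The vector representation and the character $e_4$ define a double cover
$$
   M\to SO(p,q)^0\times U(1),\qquad p+q=7,
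$$
whose kernel is generated by $[1,0,0,0]$.

If $M$ is compact, the two extensions of $\eps$ give the compact form and the form
whose maximal compact subalgebra has complexification
$\fg_{-2}\oplus\fg_0\oplus\fg_2$. This subalgebra has dimension $36$, so the second
form is $F_{4(-20)}$. If $\{p,q\}=\{5,2\}$, then $G$ has real rank at least two,
and so it is $F_{4(4)}$. It suffices to treat these two signatures.

Choose $x,u\in\R^3$ generic subject to $x_3=x_1+x_2$ and $u_3=u_1+u_2$, with
$100\,u$ close to $(4,7,11)$, and $100\,x$ close to $(5,9,14)$ or to $(3,9,12)$.
Apply Theorem \ref{BH} to
$$
   \{a_j\}=\{1,\ e^{\pm2\pi ix_k}\},\qquad \{b_j\}=\{-1,\ e^{\pm2\pi iu_k}\}.
$$
Order these points by their arguments in $(-\pi,\pi]$. The $b$'s occupy the
positions $2,4,6,8,10,12,14$ for the first choice of $x$, and $2,4,5,9,10,12,14$
for the second. So the signature is $\{7,0\}$ or $\{5,2\}$.

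The triple $(h_i)$ is real and irreducible of odd rank. The imaginary part of its
invariant Hermitian form is an invariant alternating form, and hence vanishes. Thus
the triple lies in $O(p,q)$, and $h_2$ is a reflection. The elements $h_1$ and
$-h_3$ are each a product of rotations in three orthogonal definite planes.
Therefore $(h_1,-h_2,-h_3)$ is a triple in $SO(p,q)^0$. It is dense by Lemma
\ref{big}(b).

Lift $(h_1,1)$ and $(-h_3,-1)$ to elliptic elements $m_1,m_3\in M$ which are
conjugate, in the complexification of $M$, to
$$
   [x_1,x_2,x_3,0]\qquad\text{and}\qquad
   [\tfrac12+u_1,\tfrac12+u_2,\tfrac12+u_3,\tfrac12].
$$
Then $m_2=m_1^{-1}m_3^{-1}$ lifts $(-h_2,-1)$. It has finite order, and is
conjugate in the same sense to one of the elements
$[\pm\frac12,\frac12,\frac12,\frac12]$. These two are exchanged by the reflection
in $e_1$. Counting roots, we find the following dimensions of fixed spaces:
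$$
\begin{array}{c|c|ccc|c}
  &\dim& m_1&m_2&m_3&\delta\\ \hline
 \fs  &21&3&15&3&0\\
 \fg_1&8 &2&4 &1&1\\
 \fg_2&7 &1&6 &0&0
\end{array}
$$
For the displayed representatives, the roots of $\fg_1$ fixed by $m_1$ are
$\frac12(1,1,-1,1)$ and $\frac12(-1,-1,1,1)$, and only the second is fixed by
$m_3$. So the triple is rigid in $M$ and satisfies (2).

Conjugate $m_3$ into $T$. Let $\pm\gamma$ be the only roots which are trivial on
it, and put $A=(\ker\gamma)^0$. This torus has dimension three, and $\gamma$ is
nonzero on $\fs\cap\Lie T$. Hence (3) and (4) hold, and Theorem \ref{step} applies.
\end{proof}

\begin{theorem}\label{G2}
The group $G_{2(2)}$ contains an admissible rigid triple.
\end{theorem}

\begin{proof}
Grade by the short simple root, and take $\eps=-1$ on the long one. Then
$M=U(1,1)$, and
$$
   \fg_1=V,\qquad\fg_2=\det V,\qquad\fg_3=V\otimes\det V .
$$
In Theorem \ref{BH}, take generic parameters subject to $b_1^2b_2=1$ and
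$a_1a_2=b_1b_2$. Then $h_2$ is a transvection, so the signature is $(1,1)$. By
Lemma \ref{big}(a), and because $\det h_1$ has infinite order, the triple is
Zariski dense in $GL_2$.

The element $h_2$ fixes exactly a line in each of $\fg_1,\fg_2,\fg_3$. No root is
trivial on $h_1$, and the only roots trivial on $h_3$ are $\pm\gamma$ for one root
$\gamma$ of $\fg_3$. So the three defects are $1,0,0$. The root $\gamma$ is neither
proportional nor orthogonal to the long simple root. Thus Theorem \ref{step}
applies with $A=(\ker\gamma)^0$.
\end{proof}

\section{Geometric Origin}

\begin{theorem}\label{main}
Let $G$ be a connected semisimple real algebraic group without compact factors.
The following are equivalent:
\begin{description}
\item[(1)] $G$ is of Hodge type.
\item[(2)] $G$ is the Zariski closure of the monodromy of a real local system of
geometric origin on a smooth quasi-projective variety.
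\end{description}
If $G$ is almost simple and of Hodge type, then the base can be taken to be
$\PP^1-\{0,1,\infty\}$, and there are infinitely many such $G$-local systems which
are cohomologically rigid.
\end{theorem}

\begin{proof}
The implication from (2) to (1) is known, and we recall the argument. The group $G$
is a quotient of the connected real algebraic monodromy group of
$\bigoplus_iR^if_*\R$ for a smooth projective family $f$. By \cite[\S 5]{Andre},
the latter is a normal subgroup of the derived Mumford--Tate group of a very
general fiber. The Weil operator induces an inner Cartan involution on each simple
real factor of that group. Hence $G$ is of Hodge type.

Conversely, suppose first that $G$ is almost simple and of Hodge type. By Theorems
\ref{classical}, \ref{E}, \ref{F4} and \ref{G2}, the group $G^{ad}(\R)^0$ contains
an admissible rigid triple.

For $t\in T$, let $T_t$ be the intersection of the kernels of the roots which are
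trivial on $t$. Elements of finite order are dense in $T_t$, and those close to $t$
have the same centralizer in $\fg$ as $t$. By Corollary \ref{move}, we may
therefore replace each elliptic member by one of finite order, and keep the triple
rigid. In each of our constructions, $T_t$ has positive dimension for the third
member. So we obtain infinitely many pairwise non-conjugate triples.

Let $\tilde G$ be the simply connected cover of $G$ as an algebraic group. The map
$\tilde G(\R)\to G^{ad}(\R)^0$ is onto. Lifting the first two members of the triple
gives a representation
$$
   \rho:\pi_1(\PP^1-\{0,1,\infty\})\to\tilde G(\R)
$$
with Zariski dense image and quasi-unipotent local monodromies. Let $j$ be the
inclusion of the base into $\PP^1$. The sheaf $j_*\fg$ has Euler characteristic
$$
   -\dim\fg+\sum_i\dim\fg^{g_i}=-\delta(\fg)=0,
$$
and its $H^0$ and $H^2$ vanish by density. Hence $H^1(\PP^1,j_*\fg)=0$, which is to
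say that $\rho$ is cohomologically rigid. After complexification, this group is the
tangent space to the deformations of $\rho$ with fixed local conjugacy classes. So
Theorem \ref{faerg} applies, and any faithful real representation of $G$ gives the
required local system.

In general, write $\tilde G$ as a product of $m$ almost simple groups, each of
which is noncompact and of Hodge type. Take the product of the corresponding
representations, on the base $(\PP^1-\{0,1,\infty\})^m$. Its image in $G$ is
Zariski dense. Every complex representation of $\tilde G$ is a sum of external
tensor products of representations of the factors. By the K\"unneth formula, the
associated local system is of geometric origin.
\end{proof}

\begin{corollary}\label{MT}
A noncompact simple adjoint real group is a factor of the real adjoint
Mumford--Tate group of $H^*(X,\Q)$, for some smooth projective complex variety $X$,
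if and only if it is of Hodge type.
\end{corollary}

\begin{proof}
Necessity again follows from the Weil operator. For sufficiency, let $f$ be a
family provided by Theorem \ref{main}, and let $X$ be a very general fiber. The
given group is a simple quotient of the connected real monodromy group of $f$. By
\cite{Andre}, that group is semisimple and normal in the real Mumford--Tate group
of $X$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} N. A'Campo and M. Burger, \emph{R\'eseaux arithm\'etiques et
commensurateur d'apr\`es G.~A. Margulis}, Invent. Math. 116 (1994).

\bibitem{Andre} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures
and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem{ABS} H. Azad, M. Barry and G. Seitz, \emph{On the structure of parabolic
subgroups}, Comm. Algebra 18 (1990).

\bibitem{Belkale} P. Belkale, \emph{Rigid local systems and the multiplicative
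eigenvalue problem}, Ann. of Math. 195 (2022).

\bibitem{BH} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric
function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).

\bibitem{BCE} G. Boxer, F. Calegari, M. Emerton, B. Levin, K. Madapusi Pera and
S. Patrikis, \emph{Compatible systems of Galois representations associated to the
exceptional group $E_6$}, Forum Math. Sigma 7 (2019).

\bibitem{CSUW} A. Cohen, A. Steinbach, R. Ushirobira and D. Wales, \emph{Lie
algebras generated by extremal elements}, J. Algebra 236 (2001).

\bibitem{DR} M. Dettweiler and S. Reiter, \emph{Rigid local systems and motives of
type $G_2$}, Compositio Math. 146 (2010).

\bibitem{Faergeman} J. F\ae rgeman, \emph{Motivic realization of rigid $G$-local
systems on curves and tamely ramified geometric Langlands}, arXiv:2405.18268.

\bibitem{GGK} M. Green, P. Griffiths and M. Kerr, \emph{Mumford--Tate Groups and
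Domains}, Ann. of Math. Studies 183, Princeton, 2012.

\bibitem{GLY} R. Guralnick, F. L\"ubeck and J. Yu, \emph{Rational rigidity for
$F_4(p)$}, Adv. Math. 302 (2016).

\bibitem{KatzE} N. Katz, \emph{Exponential Sums and Differential Equations}, Ann.
of Math. Studies 124, Princeton, 1990.

\bibitem{KatzR} N. Katz, \emph{Rigid Local Systems}, Ann. of Math. Studies 139,
Princeton, 1996.

\bibitem{Kostant} B. Kostant, \emph{The principal three-dimensional subgroup and
the Betti numbers of a complex simple Lie group}, Amer. J. Math. 81 (1959).

\bibitem{LLM} M. Larsen, A. Lubotzky and C. Marion, \emph{Deformation theory and
finite simple quotients of triangle groups II}, Groups Geom. Dyn. 8 (2014).

\bibitem{Pearlstein} G. Pearlstein, \emph{Variations of mixed Hodge structure,
Higgs fields, and quantum cohomology}, Manuscripta Math. 102 (2000).

\bibitem{Richardson} R. W. Richardson, \emph{A rigidity theorem for subalgebras of
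Lie and associative algebras}, Illinois J. Math. 11 (1967).

\bibitem{Serre} J.-P. Serre, \emph{Propri\'et\'es conjecturales des groupes de
Galois motiviques et des repr\'esentations $\ell$-adiques}, in Motives, Proc.
Sympos. Pure Math. 55, Part 1, 1994.

\bibitem{Simpson} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math.
IH\'ES 75 (1992).

\bibitem{Yun} Z. Yun, \emph{Motives with exceptional Galois groups and the inverse
Galois problem}, Invent. Math. 196 (2014).

\end{thebibliography}

\end{document}
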